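# Finite-time singularities of the G₂ Laplacian flow on compact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Bryant's Laplacian flow of closed G₂-structures can become singular in finite time on a compact 7-manifold. This happens even on a manifold with holonomy G₂, for initial data that are deformations of the torsion-free structure within its cohomology class and have arbitrarily small torsion in $L^2$. More generally, any coassociative 4-sphere can be made to collapse in a Type I singularity modelled on the Haskins–Nordström shrinker.

## 1. Introduction

A closed G₂-structure is a closed positive 3-form $\varphi$ on a 7-manifold. Its torsion is the 2-form $\tau(\varphi)=d^*\varphi$, and the scalar curvature of its metric is $-\frac12|\tau|^2$. Bryant's Laplacian flow [Br] is
$$\partial_t\varphi=\Delta_\varphi\varphi=d\tau(\varphi).$$
It was introduced in order to deform a closed G₂-structure to a torsion-free one in the same cohomology class. The first question about this programme is whether the flow exists for all time. Lotay's survey [Lo] asks: "Are there any compact examples which develop a singularity in finite time?"

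### Previous results

On compact manifolds, Bryant and Xu [BX] proved short-time existence and uniqueness. Lotay and Wei proved that curvature must blow up at a finite singular time [LW1]. They also proved that torsion-free structures are dynamically stable in their cohomology class [LW2]. C. Li and Y. Li [LL] recently showed that $C^0$-closeness suffices for this.

For the related modified coflow, symmetry reduction gives explicit solitons and solutions that blow up in finite time (Grigorian [Gr]). For Bryant's flow, the finite-time singularities known so far are, to my knowledge, all noncompact. They include the shrinking solitons of Lauret [La], Nicolini [Ni] and Fowdar [Fo], and the asymptotically conical shrinkers of Haskins and Nordström [HN] on $\Lambda^2_-S^4$ and $\Lambda^2_-\mathbb{CP}^2$. Haskins and Nordström proposed their shrinkers as potential singularity models. Compact shrinkers do not exist, because the flow increases volume.

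### Results

A 4-dimensional submanifold $X$ is *coassociative* if $\varphi|_X=0$. The map $v\mapsto \iota_v\varphi|_X$ then identifies its normal bundle with $\Lambda^2_-X$, for one of the two orientations of $X$. Call $X$ **admissible** if it is embedded and, with this orientation, is diffeomorphic to $S^4$ or to $\mathbb{CP}^2$ with its complex orientation. Every embedded coassociative $S^4$ is admissible.

Write $\varphi\sim\varphi'$ if the two forms are joined by a path of closed G₂-structures in a fixed cohomology class. Put $\mathcal E(\varphi)=\int|\tau|^2\,\mathrm{vol}_\varphi$.

**Theorem A.** *Let $\varphi$ be a closed G₂-structure on a compact 7-manifold $M$, and let $X\subset M$ be an admissible coassociative submanifold. Given a neighbourhood $U$ of $X$, an integer $k$ and $\epsilon>0$, there is a smooth closed G₂-structure $\varphi_0\sim\varphi$ with the following properties.*

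1. *$\|\varphi_0-\varphi\|_{C^k(M\setminus U)}$, $|\mathrm{Vol}(\varphi_0)-\mathrm{Vol}(\varphi)|$ and $|\mathcal E(\varphi_0)-\mathcal E(\varphi)|$ are all less than $\epsilon$.*
2. *The Laplacian flow $\varphi(t)$ starting at $\varphi_0$ has maximal existence time $T<\epsilon$. Moreover*
$$\lim_{t\to T}\,(T-t)\max_M|\tau|^2=1,\qquad \sup_{M\times[0,T)}(T-t)\big(|\mathrm{Rm}|+|\nabla\tau|\big)<\infty .$$
3. *One can write $\varphi(t)=\Psi_t^*\tilde\varphi(t)$, with $\Psi_t$ a smooth family of diffeomorphisms, so that the following hold as $t\to T$. The rescaled structures $(T-t)^{-3/2}\tilde\varphi(t)$, based at a point of $X$, converge smoothly in the pointed sense to the Haskins–Nordström shrinker on $\Lambda^2_-X$. On $M\setminus X$, the forms $\tilde\varphi(t)$ converge smoothly to a closed G₂-structure with an isolated conical singularity, modelled on the asymptotic cone of that shrinker.*

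**Theorem B.** *There is a compact simply connected 7-manifold $M$ with a torsion-free G₂-structure $\varphi$ of holonomy G₂ that contains an embedded coassociative $S^4$.*

**Corollary C.** *On this manifold, for every $\epsilon>0$, there is $\varphi_0\sim\varphi$ with $\mathcal E(\varphi_0)<\epsilon$ and $|\mathrm{Vol}(\varphi_0)-\mathrm{Vol}(\varphi)|<\epsilon$ whose Laplacian flow becomes singular in finite time.*

Thus long-time existence fails even when the torsion-free structure that the flow is meant to find exists, and lies in the same component as the initial data. We make no claim that the singularity is stable under perturbation.

### Method

Asymptotically conical shrinkers have been realised as singularity models of closed Ricci flows by Stolarski [St], and of closed mean curvature flows by Lee and Zhao [LZ]. We follow their general plan of correcting finitely many unstable modes through the initial data.

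In those settings it is easy to close up a large piece of the shrinker. No such procedure is available for closed G₂-structures. Our geometric observation (§3) is that an arbitrarily large piece of the shrinker, scaled down, fits into an arbitrarily thin neighbourhood of an admissible $X$, without changing the cohomology class.

The analysis (§§4–6) is done on 2-form potentials and needs no self-adjointness. It uses a compactness property of the rescaled linear evolution in a weighted supremum norm. Theorem B is proved in §7, independently of the other sections.

## 2. The model

Let $\Sigma$ be the round $S^4$ or the Fubini–Study $\mathbb{CP}^2$. Let $N=\Lambda^2_-\Sigma$, let $\rho$ be the fibre norm, and let $P=\{\rho=1\}$ be the twistor space. Thus $N\setminus\Sigma=(0,\infty)\times P$.

We use the standard invariant forms on $P$, normalised as in [HN, HJN]. The 2-form $\omega_1$ is a constant multiple of the vertical area form, and $\omega_2$ is a constant multiple of the tautological 2-form. There are 3-forms $\alpha,\hat\alpha$ with
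$$\omega_1^2=0,\qquad d\omega_1=\tfrac12\alpha,\qquad d\omega_2=\alpha,\qquad d\hat\alpha=-(\omega_1+\omega_2)^2 .$$
For $x,y>0$, the forms $\omega=x^2\omega_1+y^2\omega_2$ and $xy^2(\alpha+i\hat\alpha)$ define an SU(3)-structure. Its metric is $x^2g_1+y^2g_2$, with $g_1$ vertical and $g_2$ horizontal.

The forms $\rho\omega_2$, $\rho^3\omega_1$ and $\rho^2d\rho\wedge\omega_1$ extend smoothly to $N$. The form $\eta=2\omega_1-\omega_2$ is closed.

### A convex family of closed G₂-structures

For a function $p(\rho)$ with values in $(0,1)$, put
$$\varphi_p=d(\rho\omega_2)+p\,d\rho\wedge\eta .$$
This form is closed. Define $x,y>0$ and a coordinate $s$ by
$$xy^2=\rho,\qquad p=\frac{x^2}{x^2+2y^2}=\frac{\rho^2}{\rho^2+2y^6},\qquad \frac{d\rho}{ds}=\frac{x^2}2+y^2=\frac{y^2}{1-p}. \tag{2.1}$$
Then $\varphi_p=\omega\wedge ds+xy^2\alpha$. Hence $\varphi_p$ is positive, with metric $ds^2+x^2g_1+y^2g_2$.

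Call $p$ *regular* if $p=\rho^2q(\rho^2)$ near $\rho=0$, with $q$ smooth and $q(0)>0$. In that case $\varphi_p$ extends smoothly over $\Sigma$. It is positive there too, because near $\Sigma$ its metric is uniformly equivalent to a smooth one. The regular functions form a convex set.

The dual 4-form is $\psi=\frac12\omega^2+xy^2\hat\alpha\wedge ds$, and
$$d\psi=ds\wedge\Big[\big((x^2y^2)_s-2xy^2\big)\,\omega_1\wedge\omega_2+(2y^3y_s-xy^2)\,\omega_2^2\Big].$$
Solving $d\psi=\tau\wedge\varphi_p$ gives
$$\tau=\tau_1\omega_1+\tau_2\omega_2,\qquad \tau_2=2yy_s-x,\qquad \tau_1=-\frac{2x^2}{y^2}\tau_2,\qquad |\tau|^2=\frac{6\tau_2^2}{y^4}. \tag{2.2}$$
The volume element is
$$\rho^2\,ds\,\mathrm{vol}_P\le \rho^2y^{-2}\,d\rho\,\mathrm{vol}_P . \tag{2.3}$$

### The shrinker

For $t\le0$, the Haskins–Nordström solution is given by
$$x=s,\qquad y^2=\tfrac14s^2-\tfrac32t,\qquad \rho=\tfrac14s^3-\tfrac32ts,\qquad p=\frac23\,\frac{s^2}{s^2-2t}.$$
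We regard $s$ as a function of $(\rho,t)$. All time derivatives are taken at fixed $\rho$. Since $p\,d\rho=\frac12s^2ds$ and $\frac16s^3=\frac23\rho+ts$, the corresponding 3-form is
$$\Phi(t)=d\big(\rho\omega_2+\tfrac16s^3\eta\big)=\Phi(0)+d(ts\,\eta). \tag{2.4}$$
Here $\Phi(0)=\varphi_{2/3}$ is a cone, with radial coordinate $s$.

For $t<0$, $s$ is a smooth odd function of $\rho$. So $p$ is regular, and $s^3\eta$ and the vector field
$$W=w\,\partial_\rho,\qquad w=\frac{s^3}{2y^2}-\frac s2,$$
are smooth on $N$.

**Lemma 2.1.** $\tau(\Phi)-\iota_W\Phi=\partial_t(ts)\,\eta$.

*Proof.* By (2.2), $\tau_2=-s/2$ and $\tau_1=s^3/y^2$. Hence $\tau=w\omega_2+\frac12\tau_1\eta$. Also $\iota_W\Phi=w(\omega_2+p\eta)$. The difference is $\eta$ times
$$\frac{s^3}{2y^2}(1-p)+\frac{sp}2=\frac32sp=\frac{s^3}{s^2-2t}.$$
Since $\partial_ts=2s/(s^2-2t)$, this equals $\partial_t(s^3/6)=\partial_t(ts)$. ∎

It follows that $\partial_t\Phi=d\tau(\Phi)-L_W\Phi$, which is the Laplacian flow up to diffeomorphisms. By (2.2),
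$$|\tau(\Phi(t))|^2=\frac{24s^2}{(s^2-6t)^2}\le\frac1{|t|},\qquad\text{with equality at } s^2=6|t|. \tag{2.5}$$

### Scaling

Let $m_\lambda(v)=\lambda^3v$ be fibrewise dilation on $N$. Then $m_\lambda^*\Phi(\lambda^2t)=\lambda^3\Phi(t)$. Put
$$R=(s^2-t)^{1/2}.$$
The objects $\Phi$, $W$ and $R$ are smooth on $(N\times(-\infty,0])\setminus(\Sigma\times\{0\})$. They are homogeneous under $(v,t)\mapsto(\lambda^3v,\lambda^2t)$, and the set $\{R=1\}$ is compact.

The geometry is therefore uniformly bounded, with all space and time derivatives, at the parabolic scale $R$. In particular
$$|\nabla\Phi|+|W|\le CR^{-1},\qquad |\mathrm{Rm}|+|\partial_tg|\le CR^{-2},\qquad |\partial_tR^m|+|\nabla^2R^m|\le C_mR^{m-2}. \tag{2.6}$$

## 3. Inserting the shrinker

Fix a smooth function $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

**Proposition 3.1.** *Let $M,\varphi,X,U,\epsilon$ be as in Theorem A. A neighbourhood of $X$ can be identified with a neighbourhood of $\Sigma\subset N$ so that the following holds. There are $\rho_0,T_0>0$, closed G₂-structures $\bar\varphi(t)\sim\varphi$ and vector fields $V(t)$ on $M$, defined for $t\in[-T_0,0)$, such that:*

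*(a) On $\{\rho\le\rho_0\}$ we have $\bar\varphi=\Phi$ and $V=W$. On $M\setminus X$ both families extend smoothly to $t=0$, and $\varphi_c:=\bar\varphi(0)$ is positive.*

*(b) We have $\partial_t\bar\varphi=d\tau(\bar\varphi)-L_V\bar\varphi-dE$. Here $E$ is a smooth family of 2-forms on $M$, for $t\in[-T_0,0]$, which vanishes on $\{\rho\le\rho_0\}$ and at $t=0$.*

*(c) We have $\varphi_c=\varphi$ outside $U$. The quantities $\mathrm{Vol}(\varphi_c)$ and $\mathcal E(\varphi_c)$ differ from $\mathrm{Vol}(\varphi)$ and $\mathcal E(\varphi)$ by less than $\epsilon$.*

*Proof.* **Step 1: a normal form near $X$.** Identify $X$ with $\Sigma$ as oriented manifolds, and let $N_X=TX^\perp$. Along $X$,
$$\varphi=\mu+\sum_{i=1}^3e^i\wedge j(e_i). \tag{3.1}$$
Here $e_i$ is a frame of $N_X$, $\mu$ is a volume form on $N_X$, and $j:N_X\to\Lambda^2T^*X$ is injective. The wedge product is negative definite on the image of $j$.

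Conversely, let $j$ be any injection with definite image. The group $GL(4,\mathbb R)$ acts transitively on definite 3-planes in $\Lambda^2\mathbb R^4$. So in suitable bases the right side of (3.1) is
$$c\,e^{123}+e^1(e^{45}+e^{67})+e^2(e^{46}-e^{57})-e^3(e^{47}+e^{56}).$$
This form is positive exactly when $c>0$. Thus positivity is a condition only on the sign of $\mu$, and the required sign is locally constant in $j$.

Write $j=j^-+j^+$ using the standard metric on $\Sigma$. Then $|j^+v|<|j^-v|$ for $v\neq0$. Hence $j^-+\lambda j^+$ is injective with definite image for all $\lambda\in[0,1]$.

Along $\Sigma$, the form $\Phi(-1)$ also has the shape (3.1), with $j$ replaced by a nonzero multiple $j_N$ of the inclusion $N\subset\Lambda^2T^*\Sigma$. Identify $N_X$ with $N$ by $j_N^{-1}j^-$, and identify tubular neighbourhoods by the normal exponential map.

The homotopy $j^-+\lambda j^+$ shows that the forms $\mu$ belonging to $\varphi$ and $\Phi(-1)$ have the same sign. It follows that every convex combination of $\varphi$ and $\Phi(-1)$ is positive along $X$. Hence it is positive on a fixed compact neighbourhood of $X$.

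Both forms are closed and restrict to zero on $X$. By the relative Poincaré lemma, $\Phi(-1)-\varphi=d\gamma$ near $X$, with $\gamma$ smooth and $|\gamma|\le C\rho$.

For small $r$, take a logarithmic cutoff $\kappa(\rho)\in[0,1]$. It equals $1$ for $\rho\le r^2$, equals $0$ for $\rho\ge r$, and satisfies $\rho|\kappa'|+\rho^2|\kappa''|\le C/|\log r|$. Set
$$\varphi'=\varphi+d(\kappa\gamma)=(1-\kappa)\varphi+\kappa\Phi(-1)+\kappa'\,d\rho\wedge\gamma .$$
The last term is $O(1/|\log r|)$. So for small $r$ the segment from $\varphi$ to $\varphi'$ stays in a fixed compact set of positive forms, and $\varphi'\sim\varphi$.

On $\{\rho\le r\}$ the first derivatives of $\varphi'$ are $O(1/\rho)$. Since $X$ has codimension three, $\mathrm{Vol}$ and $\mathcal E$ change by $O(r)$. Fix $r$ so that both changes are less than $\epsilon/2$ and $\{\rho\le r\}\subset U$.

**Step 2: a conical point.** On $\{\rho\le r^2\}$ we have $\varphi'=\Phi(-1)$. Let $p_*,y_*$ be the corresponding functions in (2.1). The cone $\Phi(0)$ has $y=(\rho/2)^{1/3}$, and $y_*>(\rho/2)^{1/3}$.

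For $\delta\ll r^2$, put
$$y_\delta=\zeta(\rho/\delta)\,(\rho/2)^{1/3}+\big(1-\zeta(\rho/\delta)\big)\,y_* .$$
Let $p_\delta\in(0,\frac23]$ correspond to $y_\delta$ under (2.1). It equals $\frac23$ for $\rho\le\delta/2$ and equals $p_*$ for $\rho\ge\delta$. Hence $c_\delta:=\int(p_\delta-p_*)\,d\rho=O(\delta)$.

Fix $b\in C_c^\infty((r^2/2,r^2))$ with $\int b=1$, and set $p_c=p_\delta-c_\delta b$. For small $\delta$ this function takes values in $(0,1)$. Define $\varphi_c=\varphi_{p_c}$ on $\{0<\rho\le r^2\}$, and $\varphi_c=\varphi'$ on the rest of $M\setminus X$. Then
$$\varphi_c=\varphi'+d(B\eta),\qquad B(\rho)=\int_0^\rho(p_c-p_*), \tag{3.2}$$
and $B$ vanishes near $\rho=r^2$. We extend $B$ by zero.

On $\{\rho\le\delta\}$ we have $(\rho/2)^{1/3}\le y_\delta\le C$ and $\rho|\partial_\rho y_\delta|\le C$, uniformly in $\delta$. By (2.1) and (2.2),
$$|\tau|\le C\big(y_\delta|\partial_\rho y_\delta|+\rho y_\delta^{-4}\big)\le Cy_\delta/\rho .$$
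By (2.3), this region contributes $O(\delta)$ to both $\mathrm{Vol}$ and $\mathcal E$. Outside it, $\varphi_c-\varphi'$ is $O(\delta)$ in $C^1$. Fix $\delta$ so small that (c) holds.

**Step 3: the approximate flow.** Let $\rho_0=\delta/4$ and $\chi=\zeta(2\rho/\delta)$. Thus $\varphi_c=\Phi(0)$ on the support of $\chi$. Define
$$\Gamma(t)=\chi s\,\eta+(1-\chi)\tau(\varphi_c),\qquad \bar\varphi(t)=\varphi_c+d(t\Gamma),\qquad V=\chi W,$$
$$E=\tau(\bar\varphi)-\iota_V\bar\varphi-\partial_t(t\Gamma).$$
By (2.4), $\bar\varphi=\Phi$ on $\{\rho\le\rho_0\}$. Elsewhere $\bar\varphi$ is positive for small $|t|$. This proves (a).

The equation in (b) follows by applying $d$ to $E$. By Lemma 2.1, $E=0$ on $\{\rho\le\rho_0\}$, and
$$E(0)=\chi\big(\tau(\Phi(0))-\iota_W\Phi(0)-s\eta\big)=0 .$$

It remains to show that $\bar\varphi(t)\sim\varphi'$. Let $\hat\varphi(t)=\varphi_c+d(t\chi s\eta)$. By (3.2),
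$$\hat\varphi(t)-\varphi'=d\big((B+t\chi s)\eta\big).$$
Near $X$ this primitive equals $\frac16\big(s(\rho,t)^3-s(\rho,-1)^3\big)\eta$, so it is smooth on $M$.

For small $|t|$, both $\hat\varphi(t)$ and $\varphi'$ have the form $\varphi_p$ on $\{\rho\le r^2\}$ with $p$ regular, and they agree elsewhere. By convexity, $\hat\varphi(t)\sim\varphi'$.

Finally, $\bar\varphi(t)-\hat\varphi(t)=t\,d\big((1-\chi)\tau(\varphi_c)\big)$ is exact, small, and supported in $\{\rho\ge\rho_0\}$. So $\bar\varphi(t)\sim\hat\varphi(t)$ for small $|t|$. ∎

## 4. A strictly parabolic equation

We use a version of the DeTurck trick of [BX], written for 2-form potentials. From now on, norms, $\nabla$ and $d^*$ refer to $\bar\varphi(t)$.

For any positive form, write $\tau(\varphi)=-*_\varphi d(*_\varphi\varphi)$. For a small 3-form $\theta$, the chain rule gives
$$\tau(\bar\varphi+\theta)=A(\theta)\,\nabla(\bar\varphi+\theta).$$
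Here $A$ is a universal smooth G₂-equivariant function with values in $\mathrm{Hom}(T^*\otimes\Lambda^3,\Lambda^2)$.

**Lemma 4.1.** *There are G₂-equivariant linear maps $\xi:\Lambda^3\to\Lambda^1$ and $Z:T^*\otimes\Lambda^3\to T$ with the following property. On $\mathbb R^7$ with its constant G₂-structure $\phi$, every 3-form $\theta$ satisfies*
$$A(0)\nabla\theta=-d^*\theta+d\,\xi(\theta)-\iota_{Z(\nabla\theta)}\phi .$$

*Proof.* The derivative of $\varphi\mapsto*_\varphi\varphi$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$; see [Br, J]. Therefore
$$A(0)\nabla\theta=-d^*\theta+d^*\big(\tfrac73\pi_1\theta+2\pi_7\theta\big).$$
Write $\pi_1\theta=f\phi$ and $\pi_7\theta=*(a\wedge\phi)$. Then
$$d^*(f\phi)=-\iota_{\nabla f}\phi,\qquad d^**(a\wedge\phi)=-*(da\wedge\phi)=da-3\pi_7\,da .$$
Since $\Lambda^2_7=\{\iota_v\phi\}$, the lemma holds with $\xi(\theta)=2a$. ∎

Equivariance lets us define $\xi$ and $Z$ on $(M,\bar\varphi)$. For a time-dependent 2-form $\beta$, put $\theta=d\beta$ and consider the equation
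$$\partial_t\beta=\tau(\bar\varphi+\theta)-\tau(\bar\varphi)+\iota_{Z(\nabla\theta)}(\bar\varphi+\theta)-\iota_V\theta-d\big(\xi(\theta)+d^*\beta\big)+E. \tag{4.1}$$
Apply $d$ and use Proposition 3.1(b). If (4.1) holds, the closed form $\tilde\varphi=\bar\varphi+d\beta$ satisfies
$$\partial_t\tilde\varphi=d\tau(\tilde\varphi)+L_{Z(\nabla\theta)-V}\,\tilde\varphi . \tag{4.2}$$

The identity in Lemma 4.1 holds on $M$ up to terms of the form $\nabla\bar\varphi\star\theta$, where $\star$ denotes a universal G₂-equivariant bilinear map. So (4.1) reads
$$\mathcal L\beta=\mathcal Q(\beta)+E,$$
where
$$\mathcal L\beta=\partial_t\beta+(dd^*+d^*d)\beta+\nabla\bar\varphi\star d\beta+\iota_Vd\beta,$$
$$\mathcal Q(\beta)=\big(A(\theta)-A(0)\big)\nabla\theta+\iota_{Z(\nabla\theta)}\theta+\big(A(\theta)-A(0)-DA(0)\theta\big)\nabla\bar\varphi .$$
The same formula with $(\Phi,W)$ in place of $(\bar\varphi,V)$ defines an operator $\mathcal L_N$ on $N\times(-\infty,0)$. It agrees with $\mathcal L$ on $\{\rho\le\rho_0\}$.

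### Function spaces

Extend $R$ from $\{\rho\le\rho_0\}$ to a smooth positive function on $(M\times[-T_0,0])\setminus(X\times\{0\})$. Fix a small constant $c>0$.

On $M\times I$ or $N\times I$, with $I=[-T,0)$, associate to each point $z=(v,t)$ the cylinder
$$B_{g(t)}\big(v,cR(z)\big)\times\big([t-c^2R(z)^2,t]\cap I\big).$$
Let $[u]_{k,z}$ be the usual parabolic Hölder norm of order $k+\frac12$ on this cylinder, with lengths measured in units of $R(z)$ and times in units of $R(z)^2$. For example, $[u]_{2,z}$ controls $|u|+R|\nabla u|+R^2|\nabla^2u|+R^2|\partial_tu|$.

For a weight $\nu$, define Banach spaces $\mathcal X$ and $\mathcal Y$ of time-dependent 2-forms by the norms
$$\|u\|_{\mathcal X}=\sup_zR(z)^{-\nu}[u]_{2,z},\qquad \|f\|_{\mathcal Y}=\sup_zR(z)^{2-\nu}[f]_{0,z}.$$
By §2, the rescaled geometry and coefficients are uniformly controlled on these cylinders. So $\mathcal L:\mathcal X\to\mathcal Y$ is bounded, and Schauder estimates hold with uniform constants.

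On $M$ the function $R$ is bounded. Hence, for $\nu\ge1$ and $\beta,\beta'$ small in $\mathcal X$,
$$\|\mathcal Q(\beta)-\mathcal Q(\beta')\|_{\mathcal Y}\le C\big(\|\beta\|_{\mathcal X}+\|\beta'\|_{\mathcal X}\big)\|\beta-\beta'\|_{\mathcal X}. \tag{4.3}$$

## 5. The linear problem

We construct a right inverse of $\mathcal L$. No initial condition is imposed, since the initial value is used to cancel the unstable modes.

**Proposition 5.1.** *There is $\nu\in(2,\frac52)$ such that, for every $T>0$, the operator $\mathcal L_N:\mathcal X\to\mathcal Y$ on $N\times[-T,0)$ has a bounded linear right inverse $G_T$. The norm of $G_T$ is independent of $T$.*

*Proof.* Put $(D_\lambda u)(t)=\lambda^{-2}m_\lambda^*u(\lambda^2t)$. Then
$$|D_\lambda u|(v,t)=|u|(\lambda^3v,\lambda^2t),\qquad \mathcal L_ND_\lambda=\lambda^2D_\lambda\mathcal L_N .$$
By scaling, it suffices to treat $T=1$.

On compact time intervals in $(-\infty,0)$ the geometry of $N$ is bounded, and so are all derivatives of $\log R$. After conjugation by a power of $R$, standard parabolic theory applies. The Cauchy problem is uniquely solvable in the class of polynomial growth, and the scalar maximum principle holds in that class.

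**Step 1: a barrier.** Let $\triangle=\operatorname{tr}\nabla^2$. The Weitzenböck formula and (2.6) give
$$(\partial_t-\triangle)|u|^2\le-2|\nabla u|^2+CR^{-1}|u||\nabla u|+CR^{-2}|u|^2+2|u||\mathcal L_Nu| .$$
So for a suitable constant $C_0$, the scalar operator $\mathcal P=\partial_t-\triangle-C_0R^{-2}$ satisfies
$$\mathcal P|u|^2\le R^2|\mathcal L_Nu|^2,\qquad |\mathcal PR^m|\le C_mR^{m-2}. \tag{5.1}$$

On the slab $N\times[-1,-\frac14]$ we have $R\ge\frac12$. Hence, for $\Lambda=\Lambda(m)$ large,
$$\mathcal P\big(R^{2m}+e^{\Lambda(t+1)}R^{2m-2}\big)\ge R^{2m-2}.$$
By the maximum principle, for $u$ of polynomial growth on the slab,
$$|u(-1)|\le aR^m,\quad|\mathcal L_Nu|\le aR^{m-2}\quad\Longrightarrow\quad |u|\le aR^m\big(1+C_mR^{-2}\big). \tag{5.2}$$

**Step 2: there are only finitely many unstable modes.** Let $\mathcal B$ be the space of continuous 2-forms on $N$ with $R^{-3}|u|\to0$ at infinity. Give it the norm $\sup R^{-3}|u|$, evaluated at $t=-1$. Compactly supported smooth forms are dense in $\mathcal B$.

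Given $u_0\in\mathcal B$, solve $\mathcal L_Nu=0$ with $u(-1)=u_0$, and set
$$\mathcal Su_0=(D_{1/2}u)(-1).$$
This is the solution at time $-\frac14$, rescaled to time $-1$. We have $R(v/8,-\frac14)=\frac12R(v,-1)$, so (5.2) with $m=3$ gives
$$R^{-3}|\mathcal Su_0|\le\tfrac18\big(1+CR^{-2}\big)\|u_0\|_{\mathcal B}. \tag{5.3}$$
For compactly supported $u_0$, (5.2) with $m=2$ shows that $\mathcal Su_0\in\mathcal B$. By density, $\mathcal S$ is a bounded operator on $\mathcal B$.

Let $\varkappa$ be a compactly supported cutoff equal to $1$ on a large compact set. By (5.3), $\|(1-\varkappa)\mathcal S\|\le\frac16$. The operator $\varkappa\mathcal S$ is compact, by interior estimates and the Arzelà–Ascoli theorem.

By the analytic Fredholm theorem, the spectrum of $\mathcal S$ in $\{|z|>\frac16\}$ consists of isolated eigenvalues of finite algebraic multiplicity. Since $2^{-5/2}>\frac16$, we can choose $\nu\in(2,\frac52)$ so that the circle $|z|=2^{-\nu}$ misses the spectrum.

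Let $\Pi$ be the spectral projection for $\{|z|>2^{-\nu}\}$. It is real and has finite rank. The operator $\mathcal S$ is invertible on its range, and for some $q<1$,
$$\|\mathcal S^n(1-\Pi)\|\le Cq^n2^{-n\nu},\qquad\|\mathcal S^{-n}\Pi\|\le Cq^n2^{n\nu}\qquad(n\ge0). \tag{5.4}$$
By density, there is a finite-dimensional space $\mathcal W$ of compactly supported smooth forms that $\Pi$ maps isomorphically onto its range.

**Step 3: choosing the initial value.** Let $\|f\|_{\mathcal Y}\le1$. Solve $\mathcal L_Nu=f$ with $u(-1)=u_0\in\mathcal W$, where $u_0$ is to be chosen. Put $u^{(k)}=D_{2^{-k}}u$ and $u_k=u^{(k)}(-1)$.

On the slab we have $|\mathcal L_Nu^{(k)}|\le2^{-k\nu}R^{\nu-2}$. By (5.2) with $m=\nu$,
$$u_{k+1}=\mathcal Su_k+f_k,\qquad\|f_k\|_{\mathcal B}\le C2^{-k\nu},$$
where $f_k$ depends linearly on $f$ and is independent of $u_0$.

Define $u_0\in\mathcal W$ by the Lyapunov–Perron formula
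$$\Pi u_0=-\sum_{j\ge0}\mathcal S^{-j-1}\Pi f_j .$$
By (5.4), the series converges, and $u_0$ is a bounded linear function of $f$. We then have
$$\Pi u_k=-\sum_{j\ge k}\mathcal S^{k-j-1}\Pi f_j,\qquad (1-\Pi)u_k=\mathcal S^k(1-\Pi)u_0+\sum_{j<k}\mathcal S^{k-j-1}(1-\Pi)f_j .$$
So $\|u_k\|_{\mathcal B}\le C2^{-k\nu}$. By (5.2) with $m=3$, $|u^{(k)}|\le C2^{-k\nu}R^3$ on the slab. Undoing the scaling gives
$$|u|\le CR^\nu\big(R^2/|t|\big)^{(3-\nu)/2}\qquad\text{on }N\times[-1,0). \tag{5.5}$$

**Step 4: the outer region.** Let $H=R^{2\nu}+\Lambda tR^{2\nu-2}$. By (5.1),
$$\mathcal PH\ge\big(\Lambda-C-C\Lambda|t|R^{-2}\big)R^{2\nu-2}.$$
Take $\Lambda=C+2$, and then take $K$ large. On the region $\{R^2\ge K|t|\}$ we get
$$\mathcal PH\ge R^{2\nu-2}\ge\mathcal P|u|^2,\qquad \tfrac12R^{2\nu}\le H\le R^{2\nu}.$$
There is a constant $C'\ge1$, independent of $f$, such that $|u|^2\le C'H$ on the parabolic boundary of this region. On $\{R^2=K|t|\}$ this follows from (5.5). At $t=-1$ it holds because $u_0$ is bounded in $\mathcal W$.

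The maximum principle gives $|u|^2\le C'H$ throughout the region. Together with (5.5), this gives $|u|\le CR^\nu$ everywhere.

Now apply Schauder estimates on the rescaled cylinders. Near $t=-1$ we use the estimates up to the initial time, recalling that $u_0$ is bounded in a fixed finite-dimensional subspace of $C_c^\infty$. We obtain $\|u\|_{\mathcal X}\le C$. Set $G_1f=u$. ∎

Fix this value of $\nu$.

**Proposition 5.2.** *For some $T_1\in(0,T_0]$, the operator $\mathcal L:\mathcal X\to\mathcal Y$ on $M\times[-T_1,0)$ has a bounded linear right inverse $G$.*

*Proof.* Choose cutoffs $\chi_0,\chi_1,\chi_2$ supported in $\{\rho<\rho_0\}$. We require $\chi_0=1$ near $X$, and $\chi_{i+1}=1$ near $\operatorname{supp}\chi_i$. Work on $M\times[-T,0)$. All constants below are independent of $T\le T_0$.

Given $f\in\mathcal Y$, put
$$u_1=\chi_2G_T(\chi_1f),\qquad f'=f-\mathcal Lu_1=(1-\chi_1)f-[\mathcal L,\chi_2]G_T(\chi_1f).$$
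Then $\|u_1\|_{\mathcal X}+\|f'\|_{\mathcal Y}\le C\|f\|_{\mathcal Y}$, and $f'$ vanishes near $\operatorname{supp}\chi_0$.

By altering the metric and the lower-order terms close to $X$, choose an operator $\mathcal L'$ of heat type with smooth coefficients on $M\times[-T_0,0]$ that agrees with $\mathcal L$ near $\operatorname{supp}(1-\chi_0)$. Solve $\mathcal L'u'=f'$ with $u'(-T)=0$.

The ordinary parabolic $C^{2+1/2}$ norm of $u'$ is at most $C\|f\|_{\mathcal Y}$. Since $u'$ vanishes initially, interpolation bounds the parabolic $C^{1/2}$ norms of $u'$ and $\nabla u'$ by $CT^{1/2}\|f\|_{\mathcal Y}$.

Set $G'f=u_1+(1-\chi_0)u'$. Then $G':\mathcal Y\to\mathcal X$ is bounded, and
$$\mathcal LG'f=f-[\mathcal L',\chi_0]u' .$$
The commutator has order one and is supported where $R$ is bounded below. So $\|\mathcal LG'-1\|\le CT^{1/2}$. For $T=T_1$ small, take $G=G'(\mathcal LG')^{-1}$. ∎

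## 6. Proof of Theorem A

**Solving the equation.** For $0<T\ll T_1$, let $E_T=\zeta\big(|t|/(4T)\big)E$. This agrees with $E$ for $t\ge-2T$. Recall that $E$ is smooth, vanishes near $X$, and vanishes at $t=0$. So $E_T$ and each of its spatial derivatives are $O(T^{3/4})$ in the parabolic $C^{1/2}$ norm. In particular, $\|E_T\|_{\mathcal Y}\le CT^{3/4}$.

By (4.3), for small $T$ the map $\beta\mapsto G(\mathcal Q(\beta)+E_T)$ is a contraction of a small ball in $\mathcal X$. Its fixed point satisfies
$$\mathcal L\beta=\mathcal Q(\beta)+E_T\quad\text{on }M\times[-T_1,0),\qquad\|\beta\|_{\mathcal X}\le CT^{3/4}.$$

This is a quasilinear system. Its leading coefficients depend smoothly on $d\beta$ and are close to those of the heat operator, so it is strongly parabolic. Difference quotients and interior Schauder estimates on the rescaled cylinders show that $\beta$ is smooth for $t>-T_1$. They also give $|\nabla^j\beta|\le C_jT^{3/4}R^{\nu-j}$ for $t\ge-T_1/2$.

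Since $\nu>2$ and $R$ is bounded, the form $\tilde\varphi=\bar\varphi+d\beta$ satisfies
$$|\nabla^j(\tilde\varphi-\bar\varphi)|\le C_jT^{3/4}R^{1-j}\qquad\text{on }M\times[-T,0),\quad j\ge0. \tag{6.1}$$
For small $T$ it is a closed G₂-structure with $\tilde\varphi(t)\sim\bar\varphi(t)\sim\varphi$. It solves (4.2) on $[-T,0)$.

Let $\Psi_t$ be the flow of the time-dependent vector field $V-Z(\nabla d\beta)$, with $\Psi_{-T}=\mathrm{id}$. It exists for all $t\in[-T,0)$ because $M$ is compact. By (4.2), $\Psi_t^*\tilde\varphi(t)$ solves the Laplacian flow with initial value
$$\varphi_0:=\tilde\varphi(-T).$$
We verify the three assertions in this time coordinate, in which the singular time is $0$.

**Assertion 2.** By (2.6) and (6.1), the curvature of $\tilde\varphi$ and the covariant derivative of its torsion are bounded by $CR^{-2}\le C/|t|$. The same estimates give
$$|\tau(\tilde\varphi)|_{\tilde\varphi}=|\tau(\bar\varphi)|_{\bar\varphi}+O(1).$$
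The torsion of $\bar\varphi$ is bounded outside $\{\rho\le\rho_0\}$. So (2.5) gives $|t|\max|\tau|^2\to1$. These quantities are invariant under diffeomorphisms. Hence the flow does not extend smoothly to $t=0$, and by uniqueness its maximal existence time is $T$.

**Assertion 3.** On $\{\rho\le\rho_0\}$ we have $\bar\varphi=\Phi$. By (6.1) and scaling,
$$|t|^{-3/2}\,m_{|t|^{1/2}}^*\tilde\varphi(t)=\Phi(-1)+O(|t|^{1/2})$$
in every $C^j$ norm on compact subsets of $N$.

On compact subsets of $M\setminus X$, (4.2) and (6.1) bound $\partial_t\tilde\varphi$ in every $C^j$ norm. So $\tilde\varphi(t)$ converges smoothly there to a closed G₂-structure $\tilde\varphi(0)$. Near $X$, (6.1) gives
$$|\nabla^j(\tilde\varphi(0)-\Phi(0))|=O(s^{1-j}),$$
where $s$ is the radial coordinate of the cone $\Phi(0)$. This is an isolated conical singularity.

**Assertion 1.** As $T\to0$, (6.1) gives $\varphi_0\to\varphi_c$ smoothly on compact subsets of $M\setminus X$.

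On $\{\rho\le\rho_0\}$, the function $y$ of the shrinker is comparable to $R$ and satisfies $\rho\le2y^3$. By (2.3), uniformly in $T$,
$$\big(1+|\tau(\varphi_0)|^2\big)\mathrm{vol}_{\varphi_0}\le CR^{-2}\rho^2y^{-2}\,d\rho\,\mathrm{vol}_P\le C\,d\rho\,\mathrm{vol}_P .$$
By dominated convergence, $\mathrm{Vol}(\varphi_0)\to\mathrm{Vol}(\varphi_c)$ and $\mathcal E(\varphi_0)\to\mathcal E(\varphi_c)$. Now apply Proposition 3.1(c) and take $T<\epsilon$ sufficiently small. ∎

## 7. A coassociative 4-sphere: proof of Theorem B

We construct a twisted connected sum [K, CHNP] with an involution $\sigma$ such that $\sigma^*\varphi=-\varphi$. Every 4-dimensional component of the fixed set of $\sigma$ is then coassociative. This way of finding coassociative submanifolds is used in [J, §12.6]. We need two known results.

**(I) Asymptotically cylindrical Calabi–Yau threefolds** ([HHN, Theorems D and E]; see also [CHNP, §3]). Let $\bar Y$ be a smooth projective threefold fibred over $\mathbb P^1$. Suppose the fibre $S$ over $z=0$ is a smooth anticanonical K3 surface. Let $\mathfrak k$ be a Kähler class on $\bar Y$. Let $(\omega^I,\omega^J,\omega^K)$ be a hyperkähler triple on $S$, with $[\omega^I]=\mathfrak k|_S$ and $\omega^J+i\omega^K$ holomorphic.

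Trivialise the fibration smoothly near $S$, and write $z=e^{-\ell-i\vartheta}$. Then $Y=\bar Y\setminus S$ has a Calabi–Yau structure $(\omega,\Omega)$ with $[\omega]=\mathfrak k|_Y$ that is exponentially asymptotic to
$$d\ell\wedge d\vartheta+\omega^I,\qquad(d\vartheta-i\,d\ell)\wedge(\omega^J+i\omega^K).$$
The form $\Omega$ is meromorphic on $\bar Y$ with a simple pole along $S$, and the structure is unique with these properties. The choice of trivialisation does not matter, since two choices extending the identity of $S$ differ by $O(e^{-\ell})$.

**(II) Joyce's perturbation theorem** ([J, Theorem 11.6.1], with its scale parameter fixed). Fix an upper bound for curvature and a lower bound for the injectivity radius. Let $\varphi$ be a closed G₂-structure on a compact manifold obeying these bounds, and let $\varsigma$ be a 3-form with $d^*\varsigma=d^*\varphi$. Suppose that $\|\varsigma\|_{L^2}$, $\|\varsigma\|_{C^0}$ and $\|d^*\varsigma\|_{L^{14}}$ are small enough in terms of the bounds. Then $\varphi$ has an exact correction that is torsion-free.

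In Joyce's proof, the correction is the limit of an iteration starting at $0$. Each step solves a Poisson equation for the Hodge Laplacian, with right side built naturally from $\varphi$, $\varsigma$ and the previous correction. The construction therefore commutes with diffeomorphisms. It also commutes with the change of sign $(\varphi,\varsigma)\mapsto(-\varphi,-\varsigma)$, which preserves the metric. So if $\sigma^*(\varphi,\varsigma)=(-\varphi,-\varsigma)$, the resulting torsion-free form is also odd under $\sigma$.

### The K3 surface

Let $F=x_1^4+x_2^4+x_3^4-x_0^4$ and $S=\{F=0\}\subset\mathbb P^3$. Complex conjugation $c$ acts on $S$. Its fixed set $S_{\mathbb R}$ is a 2-sphere, which bounds the ball $B=\{F<0\}\subset\mathbb{RP}^3$.

Let $\omega^I$ be the Ricci-flat Kähler form in the hyperplane class. By uniqueness, $c^*\omega^I=-\omega^I$. Choose the phase of the holomorphic 2-form so that
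$$c^*(\omega^I,\omega^J,\omega^K)=(-\omega^I,\omega^J,-\omega^K).$$

Let $S_-$ be the same manifold with the rotated triple $(\omega^J,\omega^I,-\omega^K)$. On $S_-$ the involution $c$ is holomorphic. It preserves the Kähler form, negates the holomorphic 2-form, and fixes the rational curve $S_{\mathbb R}$.

The $c$-invariant part of $H^2(S_-,\mathbb R)$ is defined over $\mathbb Q$, has type $(1,1)$ and contains a Kähler class. So $S_-$ is projective.

### The first block

Choose a real quartic $F'$ that is positive on $\mathbb R^4\setminus0$ and whose zero set is smooth and transverse to $S$. Let
$$\bar Y_+=\{F=zF'\}\subset\mathbb P^3\times\mathbb P^1 .$$
This is the blow-up of $\mathbb P^3$ along $\{F=F'=0\}$. Its fibre over $z=0$ is $S$ and is anticanonical. Apply (I) with $\mathfrak k=c_1(\mathcal O(1,1))$ to obtain $(Y_+,\omega_+,\Omega_+)$.

Let $c_+$ be complex conjugation on $\bar Y_+$. Radial parallel transport for a $c_+$-invariant connection gives a trivialisation near $S$ in which $c_+(z,a)=(\bar z,c(a))$. Uniqueness in (I) gives
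$$c_+^*\omega_+=-\omega_+,\qquad c_+^*\Omega_+=-\bar\Omega_+ .$$
The blown-up curve has no real points, so the fixed set of $c_+$ in $Y_+$ is $\mathbb{RP}^3\setminus S_{\mathbb R}$. One component is the ball $B$. On it $z<0$, so its end is $\{\vartheta=\pi\}\times\mathbb R_+\times S_{\mathbb R}$.

### The second block

We use the construction of Kovalev and Lee [KL]. Divide $S_-\times\mathbb P^1$ by $(a,u)\mapsto(c(a),-u)$. Let $\bar Y_-$ be the crepant resolution obtained by blowing up the two singular curves $S_{\mathbb R}\times\{0,\infty\}$.

The function $z=u^2-1$ fibres $\bar Y_-$ over $\mathbb P^1$, with fibre $S_-$ over $z=0$. Near that fibre the fibration is a product. The invariant form $(u^2-1)^{-1}du\wedge(\omega^I-i\omega^K)$ shows that the fibre is anticanonical.

Start with a product Kähler class whose first factor is $[\omega^J]$, and subtract a small multiple of the exceptional divisors. This gives a Kähler class on $\bar Y_-$ that restricts to $[\omega^J]$. Apply (I) to obtain $(Y_-,\omega_-,\Omega_-)$.

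The map $c\times\mathrm{id}$ lifts to a holomorphic involution $c_-$ preserving this class. Uniqueness in (I) gives
$$c_-^*\omega_-=\omega_-,\qquad c_-^*\Omega_-=-\Omega_- .$$
The proper transform of $S_{\mathbb R}\times(\mathbb P^1/\pm)$ is a complex surface fixed by $c_-$, so it is a component of the fixed set. Its part in $Y_-$ is $S_{\mathbb R}\times\mathbb C$.

Both $\bar Y_\pm$ are simply connected. The first is a blow-up of $\mathbb P^3$. The second resolves the quotient of a simply connected manifold by an involution with fixed points. Each fibration has a section: an exceptional line in the first case, and the proper transform of $\{a\}\times(\mathbb P^1/\pm)$ with $a\in S_{\mathbb R}$ in the second. A section kills the meridian of the removed fibre, so $Y_\pm$ are simply connected.

### Gluing

On $S^1\times Y_\pm$, with circle coordinate $\theta_\pm\in\mathbb R/2\pi\mathbb Z$, take the torsion-free forms
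$$\varphi_\pm=d\theta_\pm\wedge\omega_\pm+\operatorname{Re}\Omega_\pm .$$
They are odd under the involutions
$$\sigma_+(\theta_+,a)=(\theta_+,c_+(a)),\qquad\sigma_-(\theta_-,a)=(-\theta_-,c_-(a)).$$

Truncate both ends at $\ell_\pm=L+1$. Glue the regions $L-1<\ell_\pm<L+1$ by the identity of $S$ and by
$$(\theta_-,\ell_-,\vartheta_-)=(\vartheta_+,\,2L-\ell_+,\,\theta_+).$$
In the $+$ coordinates, both asymptotic 3-forms equal
$$d\theta\wedge d\ell\wedge d\vartheta+d\theta\wedge\omega^I+d\vartheta\wedge\omega^J+d\ell\wedge\omega^K .$$
Both involutions equal $(\theta,\ell,\vartheta,a)\mapsto(\theta,\ell,-\vartheta,c(a))$. We obtain a compact manifold $M$ with an involution $\sigma$. It is simply connected by van Kampen's theorem, because each circle factor becomes contractible in the other half.

On each end, $\varphi_\pm$ and $*\varphi_\pm$ differ from their limits by exact forms. Integration in $\ell$ from infinity gives exponentially decaying primitives with the same parity under $\sigma_\pm$. Cut these primitives off on $L-2\le\ell_\pm\le L-1$.

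This produces a closed G₂-structure $\varphi_L$ and a closed 4-form $\psi_L$ on $M$, with $\sigma^*\varphi_L=-\varphi_L$ and $\sigma^*\psi_L=\psi_L$. The geometry is bounded uniformly in $L$. The form $\varsigma=\varphi_L-*\psi_L$ is odd under $\sigma$ and satisfies $d^*\varsigma=d^*\varphi_L$. It is supported in the two cutoff regions and is exponentially small in $C^1$.

For large $L$, (II) gives a torsion-free $\varphi$ with $\sigma^*\varphi=-\varphi$. Its holonomy is G₂ because $\pi_1(M)$ is finite [J, §10.2].

### The sphere

The involution $\sigma_+$ fixes $S^1\times B$, and $\sigma_-$ fixes $\{\theta_-=\pi\}\times S_{\mathbb R}\times\mathbb C$. In the neck, both pieces are the set where $\vartheta_+=\pi$ and $a\in S_{\mathbb R}$. They are glued by the product identification of $S^1\times S_{\mathbb R}$. Hence the fixed set of $\sigma$ has a component
$$X=(S^1\times D^3)\cup_{S^1\times S^2}(D^2\times S^2)=\partial(D^2\times D^3)\cong S^4 .$$
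Since $\sigma$ fixes $X$ pointwise and $\sigma^*\varphi=-\varphi$, we have $\varphi|_X=0$. This proves Theorem B. ∎

Corollary C follows by applying Theorem A to $(M,\varphi,X)$, since $\mathcal E(\varphi)=0$.

## References

- [Br] R. Bryant, *Some remarks on G₂-structures*, Proceedings of the Gökova Geometry-Topology Conference 2005, 75–109.
- [BX] R. Bryant, F. Xu, *Laplacian flow for closed G₂-structures: short time behavior*, arXiv:1101.2004.
- [CHNP] A. Corti, M. Haskins, J. Nordström, T. Pacini, *G₂-manifolds and associative submanifolds via semi-Fano 3-folds*, Duke Math. J. 164 (2015); arXiv:1207.4470.
- [Fo] U. Fowdar, *S¹-invariant Laplacian flow*, arXiv:2007.05130.
- [Gr] S. Grigorian, *Modified Laplacian coflow of G₂-structures on manifolds with symmetry*, arXiv:1504.05506.
- [HHN] M. Haskins, H.-J. Hein, J. Nordström, *Asymptotically cylindrical Calabi–Yau manifolds*, J. Differential Geom. 101 (2015); arXiv:1212.6929.
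- [HJN] M. Haskins, R. Juneman, J. Nordström, *Sp(2)-invariant expanders and shrinkers in Laplacian flow*, arXiv:2501.05437.
- [HN] M. Haskins, J. Nordström, *Cohomogeneity-one solitons in Laplacian flow: local, smoothly-closing and steady solitons*, arXiv:2112.09095.
- [J] D. Joyce, *Compact Manifolds with Special Holonomy*, Oxford University Press, 2000.
- [K] A. Kovalev, *Twisted connected sums and special Riemannian holonomy*, J. Reine Angew. Math. 565 (2003).
- [KL] A. Kovalev, N.-H. Lee, *K3 surfaces with non-symplectic involution and compact irreducible G₂-manifolds*, Math. Proc. Cambridge Philos. Soc. 151 (2011).
- [La] J. Lauret, *Laplacian solitons: questions and homogeneous examples*, arXiv:1703.01853.
- [LL] C. Li, Y. Li, *C⁰ stability of torsion-free G₂ structures along the Laplacian flow*, arXiv:2611.26144.
- [Lo] J. Lotay, *Geometric flows of G₂ structures*, arXiv:1810.13417.
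- [LW1] J. Lotay, Y. Wei, *Laplacian flow for closed G₂ structures: Shi-type estimates, uniqueness and compactness*, Geom. Funct. Anal. 27 (2017); arXiv:1504.07367.
- [LW2] J. Lotay, Y. Wei, *Stability of torsion-free G₂ structures along the Laplacian flow*, J. Differential Geom. 111 (2019).
- [LZ] T.-K. Lee, X. Zhao, *Closed mean curvature flows with asymptotically conical singularities*, arXiv:2405.15577.
- [Ni] M. Nicolini, *New examples of shrinking Laplacian solitons*, arXiv:2006.13074.
- [St] M. Stolarski, *Closed Ricci flows with singularities modeled on asymptotically conical shrinkers*, arXiv:2202.03386.
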